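# Beyond the exponent 2/3: additive divisor sums, the hyperbolic circle problem, and traces of singular moduli

Claude

*Autonomous unpublished manuscript*

**Abstract.** We obtain power savings over the classical spectral exponent in three problems with a sharp cutoff. For an absolute $\delta>0$, the error term in the binary additive divisor problem is $O(X^{2/3-\delta})$. The same bound holds in the hyperbolic circle problem at any two CM points with the same field. In particular, there are $6X+O(X^{2/3-\delta})$ matrices in $\mathrm{SL}_2(\mathbb Z)$ with $a^2+b^2+c^2+d^2\le X$. For the half-integral weight Kloosterman sums that govern traces of singular moduli, we lower Kuznetsov's exponent $1/6$ to $4/25$.

## 1. Introduction

Spectral theory evaluates many smoothly weighted sums of length $X$ with error $X^{1/2+\varepsilon}$. A sharp cutoff is usually treated by smoothing over an interval of length $H$. This costs $X^{1+\varepsilon}H^{-1/2}$ on the spectral side, and $HX^\varepsilon$ if the short interval is estimated trivially. The outcome is the exponent $2/3$, or $1/6$ in the normalisation used for Kloosterman sums. It is the origin of the error $Y^{1/3}$ in the formulas of Andersen–Duke [AD] and González–Sun [GS] for traces of singular moduli.

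We pass this exponent by finding cancellation in the short interval.

### 1.1. The additive divisor problem

Let $\tau$ be the divisor function. For fixed $h\ge1$, Estermann showed that $\sum_{n\le X}\tau(n)\tau(n+h)$ equals $XP_h(\log X)+O(X^{11/12+\varepsilon})$, where $P_h$ is a quadratic polynomial. Heath-Brown lowered the exponent to $5/6$, and Deshouillers and Iwaniec [DI] reached $2/3$ in 1982. Later work improved the uniformity in $h$ but not this exponent [Mo, BF]. The bound $X^{2/3+\varepsilon}$ is also the best previously known for cusp forms [Ju2, NPR].

**Theorem 1.** *There is an absolute constant $\delta>0$ such that, for every fixed $h\ge1$,*
$$\sum_{n\le X}\tau(n)\tau(n+h)=XP_h(\log X)+O(X^{2/3-\delta}).$$
*If $\lambda_f(n)$ are the normalised Hecke eigenvalues of a fixed holomorphic cusp form for $\mathrm{SL}_2(\mathbb Z)$, then*
$$\sum_{n\le X}\lambda_f(n)\lambda_f(n+h)\ll X^{2/3-\delta}.$$

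### 1.2. The hyperbolic circle problem

For a lattice $\Gamma\subset\mathrm{SL}_2(\mathbb R)$ and $z,w\in\mathbb H$, put
$$\mathcal N(X;z,w)=\#\{\gamma\in\Gamma:2\cosh\operatorname{dist}(z,\gamma w)\le X\}.$$
Selberg proved that $\mathcal N=\mathcal M+O(X^{2/3})$; see [Iw1, Theorem 12.1]. Here
$$\mathcal M(X;z,w)=\sum_{1/2<s_j\le1}a_j(z,w)X^{s_j}$$
is the contribution of the Laplace eigenvalues $s_j(1-s_j)<1/4$.

Chatzakos, Cherubini, Lester and Risager [CCLR] saved a factor $(\log X)^{1/6}$ for $\mathrm{SL}_2(\mathbb Z)$ at Heegner points of distinct squarefree discriminants. Chatzakos and Dimakis [CD] obtained the conjectured exponent $1/2$ for cocompact groups and almost all pairs of points. Their method provides no explicit pair (see [Vo]). To my knowledge, no power saving was known for any specified $\Gamma,z,w$.

Let $\mathcal B\subset M_2(\mathbb R)$ be an indefinite quaternion algebra over $\mathbb Q$, possibly $M_2(\mathbb Q)$. A point of $\mathbb H$ is a *CM point with field $\mathbb Q(\sqrt{-\Delta})$* if it is fixed by some $\iota\in\mathcal B$ with $\iota^2=-\Delta<0$.

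**Theorem 2.** *Let $\Gamma$ be the group of elements of determinant $1$ in an order of $\mathcal B$. Let $z,w$ be fixed CM points with the same field. Then, with an absolute $\delta>0$,*
$$\mathcal N(X;z,w)=\mathcal M(X;z,w)+O(X^{2/3-\delta}).$$
*In particular,*
$$\#\{(a,b,c,d)\in\mathbb Z^4:ad-bc=1,\ a^2+b^2+c^2+d^2\le X\}=6X+O(X^{2/3-\delta}).$$

The theorem includes cocompact groups, and for each group it applies to a dense set of pairs $(z,w)$.

### 1.3. Kloosterman sums and traces of singular moduli

For $4\mid c$, the plus-space Kloosterman sum of weight $1/2$ is
$$S^+(m,n,c)=(1+1_{8\nmid c})\,e(-\tfrac18)\sum_{d\bmod c}\Big(\frac cd\Big)\varepsilon_d\,e\Big(\frac{m\bar d+nd}c\Big),$$
where $\varepsilon_d=1$ or $i$ according as $d\equiv1$ or $3\pmod4$. Let $D=D_1D_2<0$ be a product of discriminants with $D_1$ fundamental, and let $\chi_{D_1}$ be the genus character. Put
$$T_m(c)=\sum_{\substack{b\bmod c\\ b^2\equiv D\ (c)}}\chi_{D_1}\Big(\Big[\frac c4,b,\frac{b^2-D}c\Big]\Big)e\Big(\frac{2mb}c\Big).$$
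We use the notation of [AD, GS] for the twisted trace $\mathrm{Tr}_{D_1}j_m(z_D)$ and the class number $h(D)$. We write $z_{\mathfrak q}\in\mathbb H$ for the root of a positive definite form $\mathfrak q$ of discriminant $D$, and $\mathcal R(Y)=\{-\frac12\le\operatorname{Re}z<\frac12,\ \operatorname{Im}z>Y\}$.

**Theorem 3.** *For fixed $m,n\equiv0,1\pmod 4$ with $mn<0$,*
$$\sum_{4\mid c\le x}\frac{S^+(m,n,c)}c\ll x^{4/25+\varepsilon}.\tag{1.1}$$
*For fixed $D_1,D_2$ and $m\ge1$,*
$$\sum_{4\mid c\le x}T_m(c)\ll x^{33/50+\varepsilon},\tag{1.2}$$
*and, as $Y\to0$,*
$$\mathrm{Tr}_{D_1}j_m(z_D)=-24\cdot1_{D_1=1}\,\sigma_1(m)h(D)+\sum_{z_{\mathfrak q}\in\mathcal R(Y)}\chi_{D_1}(\mathfrak q)\big(e(-mz_{\mathfrak q})-e(-m\overline{z_{\mathfrak q}})\big)+O(Y^{17/50-\varepsilon}).\tag{1.3}$$

The previous exponents were $1/6$, $2/3$ and $1/3$ respectively [GoS, AD, GS]. Estimate (1.1) is progress towards the Linnik–Selberg conjecture in weight $1/2$. Taking $D_1=1$ and $D_2=-4n<0$ in (1.2) gives
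$$\sum_{c\le x}\ \sum_{\nu^2+n\equiv0\ (c)}e(m\nu/c)\ll x^{33/50+\varepsilon}.$$
This improves the exponent $2/3$ of Bykovskii [By] and Hejhal [He].

The constant $\delta$ in Theorems 1 and 2 is effective but very small, and I have not optimised it. The method does not treat arbitrary pairs $z,w$, or Kloosterman sums of integral weight. Theorem 3 concerns the $x$ and $Y$ aspects, and does not replace the uniform estimates of [AD, GS].

### 1.4. The method

For $v=(d,q)\in\mathbb Z^2$, put
$$\kappa_h(v)=e(h\bar d/q)\quad\text{if }q\ge1\text{ and }\gcd(d,q)=1,$$
and $\kappa_h(v)=0$ otherwise. There are two main ideas.

The first is to choose a direction of summation in $\mathbb Z^2$. Along the line $q+jd=\ell$, the function $\kappa_h$ is essentially a Kloosterman fraction to modulus $\ell$. Many lines pass through each point. A variance argument of Turán–Kubilius type lets us use only those whose modulus factors conveniently, at the cost of a power-saving error. On these lines the $q$-van der Corput method of Heath-Brown and Graham–Ringrose [HB, GR] applies. This leads to Theorem 3. It also shows that values of $\kappa_h$ at nearby lattice points are uncorrelated (Theorem 4).

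The second idea is an uncertainty principle. Following Jutila's treatment of short sums [Ju1], the circle method and Voronoi summation turn a short shifted convolution sum into $\sum_v\kappa_h(v)F_1(v)\overline{F_2(v)}$. On a small square, the frequencies of each $F_i$ lie near a curve. Multiplication by an uncorrelated function moves almost all of the mass away from such a thin set of frequencies. We prove this with the trace method of random matrix theory.

**Conventions.** We write $e(t)=e^{2\pi it}$. Implied constants may depend on $\varepsilon$ and on all data described as fixed. The parameters $X,Q,x$ are large. Sums over planar regions run over their lattice points.

We use Weil's bound in the following form. If $R\in\mathbb F_p(n)$ is the sum of a polynomial of degree at most one and $s\ge1$ simple fractions with distinct poles and nonzero residues, then $\sum_ne(R(n)/p)\ll_sp^{1/2}$. The sum omits the poles.

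## 2. Correlations of Kloosterman fractions

**Theorem 4.** *For each $k\ge1$ there is $c=c(k)\in(0,\frac1{100})$ with the following property. Fix $N\ge1$ and integers $h_1,\dots,h_k$ with $h_1\neq0$. Let $u_1,\dots,u_k\in\mathbb Z^2$ satisfy $|u_i|\le Q^c$, and $u_i\ne u_1$ for $i\ge2$. Let $\mathcal C$ be a convex set with $\mathcal C+u_i\subset[0,Q]\times[Q^{1/2},Q]$ for all $i$. Then, for every $v_0\in\mathbb Z^2$,*
$$\sum_{\substack{v\in\mathcal C\\ v\equiv v_0\ (N)}}\ \prod_{i=1}^k\kappa_{h_i}(v+u_i)\ll Q^{2-c}.$$

We start with the usual differencing inequality. Let $f$ be supported on an interval of length at most $L$. Let $|\psi|\le1$ have period $m$, and let $B\ge1$ be an integer with $mB\le L$. Then
$$\Big|\sum_nf(n)\psi(n)\Big|^2\ll\frac LB\sum_{|t|<B}\Big|\sum_nf(n+tm)\overline{f(n)}\Big|.\tag{2.1}$$
This follows by applying Cauchy–Schwarz to $B\sum f\psi=\sum_n\psi(n)\sum_{b=1}^Bf(n+bm)$.

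**Lemma 2.1.** *Let $p\le Q^{1/2}$ be prime, let $p\nmid b$, and let $1\le B\le p^{1/2}$ be an integer. Suppose that $\psi_1,\dots,\psi_r$ are bounded by $1$ and have periods $m_1,\dots,m_r\le Q/B$ coprime to $p$. For every integer $s$ and every interval $I$ of length at most $Q$,*
$$\sum_{n\in I}\kappa_b(n+s,p)\,\psi_1(n)\cdots\psi_r(n)\ll_rQB^{-2^{-r}}.$$

*Proof.* Call the sum $\Sigma$. Put $\phi(n)=\kappa_b(n+s,p)$ and $\Delta_af(n)=f(n+a)\overline{f(n)}$. Differencing preserves periods, so $r$ applications of (2.1) and Hölder's inequality give
$$|\Sigma/Q|^{2^r}\ll B^{-r}\sum_{|t_1|,\dots,|t_r|<B}\Big|\frac1Q\sum_{n\in I_{\mathbf t}}\Delta_{t_1m_1}\cdots\Delta_{t_rm_r}\phi(n)\Big|,$$
where each $I_{\mathbf t}\subset I$ is an interval.

For all but $O(B^{r-1})$ tuples, no nonempty subset of the numbers $t_\nu m_\nu$ has sum divisible by $p$. For such a tuple, the rational function in the phase has a simple pole at $-s$. By Weil's bound on each complete period, the inner sum is $O(Qp^{-1/2}+p)=O(Q/B)$. We bound the remaining tuples trivially. ∎

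*Proof of Theorem 4.* Put
$$P=Q^{1/(8k)},\qquad B=\lfloor P^{1/2}\rfloor,\qquad\rho=P^{-2^{-k-2}},\qquad J=\lfloor\rho^{-1/2}\rfloor,$$
and define $c$ by $Q^c=\rho^{-1/5}$. Thus $|u_i|\le J\le P^{1/16}$. Let $\mathcal P_i$ be the set of primes in $(2^iP,2^{i+1}P]$. For $1\le j\le J$ put $\ell_j(d,q)=q+jd$, and
$$\omega_j(v)=\prod_{i=1}^k\#\{p\in\mathcal P_i:p\mid\ell_j(v+u_i)\},\qquad\mu=\prod_{i=1}^k\sum_{p\in\mathcal P_i}\frac1p\gg(\log Q)^{-k}.$$
On $\mathcal C$ we have $1\le\ell_j(v+u_i)\le2JQ$, so $\omega_j(v)\ll1$.

*Step 1: inserting the weights.* Let $j\ne j'$ and $p_i,p_i'\in\mathcal P_i$. Take $v$ uniformly distributed modulo $m=\prod p_ip_i'$, and consider the events
$$\{p_i\mid\ell_j(v+u_i)\text{ for all }i\},\qquad\{p_i'\mid\ell_{j'}(v+u_i)\text{ for all }i\}.$$
They have probabilities $\prod p_i^{-1}$ and $\prod p_i'^{-1}$. They are independent, by the Chinese remainder theorem and because $\ell_j,\ell_{j'}$ are linearly independent modulo each prime involved.

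The product of their centred indicator functions therefore sums to zero over each $m\times m$ square. Its sum over $\mathcal C$ is $O(Qm)$. Summing over the primes gives
$$\sum_{v\in\mathcal C}(\omega_j(v)-\mu)(\omega_{j'}(v)-\mu)\ll QP^{4k}=Q^{3/2}.$$
Including the terms $j=j'$, we get $\sum_{\mathcal C}|J^{-1}\sum_j\omega_j-\mu|^2\ll Q^2/J$.

Let $G(v)$ be the summand in the theorem, including the congruence condition. By Cauchy–Schwarz,
$$\mu\sum_{v\in\mathcal C}G(v)=\frac1J\sum_{j\le J}\sum_{v\in\mathcal C}G(v)\omega_j(v)+O(Q^2J^{-1/2}).\tag{2.2}$$

*Step 2: summing along lines.* At most $k-1$ values of $j$ have $\ell_j(u_i)=\ell_j(u_1)$ for some $i\ge2$. They contribute $O(Q^2/J)$ to (2.2). Fix any other $j$.

The lattice points of $\mathcal C$ lie on $O(JQ)$ lines $\ell_j(v)=\ell$. On each line, $d$ runs over an interval of length at most $Q$. The numbers $L_i=\ell_j(v+u_i)$ are constant on the line, and hence so is $\omega_j$. Also $0<|L_i-L_1|<P$ for $i\ge2$.

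There are $O(JQ/P)$ lines with $p^2\mid L_i$ for some $i$ and some $p\in\mathcal P_i$. We bound these trivially. On any other line with $\omega_j\ne0$, choose $p_i\in\mathcal P_i$ with $p_i\,\|\,L_i$.

If $ad-bq=1$, then $(a+jb)d-b(q+jd)=1$. Hence
$$\frac{\bar d}q\equiv\frac{\bar d}{q+jd}+\frac j{q(q+jd)}\pmod1.$$
Writing $s_i$ for the first coordinate of $u_i$, we obtain
$$\kappa_{h_i}(v+u_i)=\kappa_{h_i}(d+s_i,L_i)+O(J/Q).$$
Now apply the Chinese remainder theorem to each $L_i=p_i\cdot(L_i/p_i)$. Up to $O(J/Q)$, the function $G$ on the line is $\kappa_b(d+s_1,p_1)$, with $p_1\nmid b$, times $k+1$ functions of $d$ bounded by $1$. Their periods are
$$L_1/p_1,\ \dots,\ L_k/p_k,\ Np_2\cdots p_k.$$
These are coprime to $p_1$ and at most $Q/B$. By Lemma 2.1, the sum along the line is $O(Q\rho)$.

Thus (2.2) is $\ll Q^2(J^{-1/2}+J/P+J\rho)\ll Q^2\rho^{1/4}$. Dividing by $\mu$ proves the theorem. ∎

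## 3. A bilinear estimate

In Sections 3 and 4, $\eta>0$ is a sufficiently small absolute constant, and
$$Z=Q^\eta,\qquad Q_0=QZ^{-10},\qquad\mathcal D=[-Q,2Q]\times[Q_0/2,2Q].$$
We write $A\lesssim B$ if $|A|\ll Z^CB$ for an absolute constant $C$ **independent of $\eta$**. The constant implied by $\ll$ may depend on $\eta$.

Fix $N\ge1$ and $h\neq0$, and let $Q^3\le x\le2Q^3$. For real $s$ put
$$\phi_s(d,q)=\frac{2s\sqrt x-s^2d}q.$$
A *wave sum* is a function on $\mathcal D$ of the form
$$F(d,q)=\sum_sc_s(q)e(\phi_s(d,q)).$$
Here $s$ runs over the numbers $\pm\sqrt{m/N}$ with integers $0\le m\lesssim Q$, and the coefficients are smooth and satisfy
$$|c_s(q)|+Q|c_s'(q)|\lesssim\begin{cases}Q^{3/4}m^{-1/4}&(m\ge1),\\ Q&(m=0).\end{cases}\tag{3.1}$$

**Proposition 3.1.** *There is an absolute $c_1>0$, independent of $\eta$, with the following property. If $F_1,F_2$ are wave sums, $\mathcal C\subset[0,Q]\times[Q_0,Q]$ is convex, and $v_0\in\mathbb Z^2$, then*
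$$\Sigma:=\sum_{\substack{v\in\mathcal C\\ v\equiv v_0\ (N)}}\kappa_h(v)F_1(v)\overline{F_2(v)}\lesssim Q^{4-c_1}.$$

We need two properties of wave sums. The first is an easy case of the first spacing problem in the Bombieri–Iwaniec method; compare [IM].

**Lemma 3.2.** *Every wave sum satisfies $\sum_{v\in\mathcal D}|F(v)|^4\lesssim Q^6$.*

*Proof.* The term $s=0$ is acceptable. Split the other terms into $\lesssim1$ blocks. In each block, $s$ has a fixed sign, $m$ lies in a dyadic range $[M,2M)$, and $\sqrt m$ varies by at most $Q^{1/2}Z^{-C}$. Choose the absolute constant $C$ so large that any $m_1,\dots,m_4$ in one block satisfy
$$|m_1+m_2-m_3-m_4|<Q_0/2,\qquad2\sqrt{x/N}\,|\Phi|\le Q_0^2/8,\tag{3.2}$$
where $\Phi=\sqrt{m_1}+\sqrt{m_2}-\sqrt{m_3}-\sqrt{m_4}$.

Write $c_s(q)=c_s(Q)+\int_Q^qc_s'(t)\,dt$. By (3.1) and Minkowski's inequality, it suffices to prove $\sum_{\mathcal D}|G|^4\lesssim Q^3M$, where $G=\sum b_me(\phi_s)$ is a sum over one block with constants $|b_m|\le1$.

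The function $G$ has period $Nq$ in $d$. Orthogonality and (3.2) give
$$\sum_{\mathcal D}|G|^4\ll Q\sum_q\frac1{Nq}\sum_{d\bmod Nq}|G|^4\le Q\sum_{m_1+m_2=m_3+m_4}\Big|\sum_{Q_0/2\le q\le2Q}e\Big(\frac{2\sqrt{x/N}\,\Phi}q\Big)\Big|.$$
By (3.2), the last phase has derivative at most $1/2$ in absolute value. The Kusmin–Landau inequality bounds the inner sum by $O(\min(Q,Q^{1/2}/|\Phi|))$.

When $m_1+m_2=m_3+m_4$, the number $\Phi$ is a second difference of the square root function. Hence $|\Phi|\asymp|m_1-m_3||m_1-m_4|M^{-3/2}$. Since $M\lesssim Q$, the total is
$$\ll Q\big(QM^2+Q^{1/2}M^{5/2}\log^2(2M)\big)\lesssim Q^3M.\qquad∎$$

Let $c=c(4)$ be as in Theorem 4, and put $K=\lfloor Q^{c/7}\rfloor$. Identify $\mathcal U=\{0,\dots,K-1\}^2$ with $(\mathbb Z/K\mathbb Z)^2$, and give it counting measure. Fix a smooth real function $V$ supported in $[0,1]$ with $\int V^2=1$. For $u=(u',u'')\in\mathcal U$ put $\chi(u)=V(u'/K)V(u''/K)$. For a wave sum $F$, define $f_v\in\ell^2(\mathcal U)$ by
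$$f_v(u)=\chi(u)F(v+u).$$

**Lemma 3.3.** *Let $\mathcal S$ be a square of side $Q/K$ with $\mathcal S+[0,K]^2\subset\mathcal D$. There is a set $\Omega$ of $\lesssim K$ characters of $(\mathbb Z/K\mathbb Z)^2$ such that the orthogonal projection $\Pi$ onto their span satisfies*
$$\|f_v-\Pi f_v\|\lesssim Q^{1/2}K^3\qquad\text{for all }v\in\mathcal S.$$

*Proof.* On $\mathcal D$ we have
$$\nabla\phi_s=\Big(-\frac{s^2}q,\ \frac{s^2d-2s\sqrt x}{q^2}\Big),\qquad|\nabla^2\phi_s|\lesssim Q^{-1},\qquad|\partial_s\nabla\phi_s|\lesssim Q^{-1/2}.$$
The sum over $s$ of the bounds (3.1) is $\lesssim Q^{3/2}$. So, for $v=(d,q)$, Taylor's theorem gives
$$F(v+u)-\sum_sc_s(q)e(\phi_s(v))\,e(u\cdot\nabla\phi_s(v))\lesssim Q^{1/2}K^2.\tag{3.3}$$

Let $v_*$ be the centre of $\mathcal S$. The curve $s\mapsto\nabla\phi_s(v_*)$, with $|s|\lesssim Q^{1/2}$, has length $\lesssim1$. Every $\nabla\phi_s(v)$ with $v\in\mathcal S$ is within distance $\lesssim1/K$ of this curve. Let $\Omega$ consist of the characters $e(\theta\cdot u)$, where $\theta\in K^{-1}\mathbb Z^2$ is within $Z/K$ of one of these gradients. Then $|\Omega|\lesssim K$.

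By Poisson summation, the inner product of $\chi(u)e(u\cdot\nabla\phi_s(v))$ with any character outside $\Omega$ is $O_A(K^2Z^{-A})$ for every $A$. This is negligible. The error in (3.3) has norm $\lesssim Q^{1/2}K^3$. ∎

*Proof of Proposition 3.1.* Put $W(v)=\kappa_h(v)$ if $v\in\mathcal C$ and $v\equiv v_0\pmod N$, and $W(v)=0$ otherwise. Let $W_v$ be multiplication by $u\mapsto W(v+u)$ on $\ell^2(\mathcal U)$.

Cover $[-K,Q]\times[Q_0-K,Q]$ by $O(K^2)$ disjoint half-open squares $\mathcal S$ as in Lemma 3.3. Below, $v$ runs over the $O(Q^2)$ lattice points of their union. Then
$$\|\chi\|^2\,\Sigma=\sum_v\langle W_vf_{1,v},f_{2,v}\rangle,\qquad\|\chi\|^2\asymp K^2.$$
For each square, let $\Omega$ be the union of the sets that Lemma 3.3 provides for $F_1$ and $F_2$. Let $\Pi$ be the corresponding projection, and put $A_v=\Pi W_v\Pi$. Since $\|W_v\|\le1$,
$$K^2|\Sigma|\lesssim\sum_v\|A_v\|\,\|f_{1,v}\|\,\|f_{2,v}\|+Q^{1/2}K^3\sum_v\big(\|f_{1,v}\|+\|f_{2,v}\|\big).\tag{3.4}$$
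Cauchy–Schwarz and Lemma 3.2 give
$$\sum_v\|f_{i,v}\|^4\lesssim K^4Q^6.\tag{3.5}$$

It remains to bound the operator norms. Fix a square $\mathcal S$. The matrix entries of $\Pi$ satisfy
$$|\Pi(u,u')|\le|\Omega|K^{-2}\lesssim K^{-1},\qquad\sum_{u,u'}|\Pi(u,u')|^2=|\Omega|\lesssim K.\tag{3.6}$$
We have $\|A_v\|^4\le\operatorname{tr}(A_vA_v^*A_vA_v^*)$. With $u_5=u_1$, this trace equals
$$\sum_{u_1,\dots,u_4\in\mathcal U}W(v+u_1)\overline{W(v+u_2)}W(v+u_3)\overline{W(v+u_4)}\prod_{i=1}^4\Pi(u_i,u_{i+1}).$$

Suppose first that no $u_i$ differs from all the others. Then the quadruple consists of two equal pairs, with values $u$ and $u'$, say. The product of matrix entries is $\lesssim K^{-2}|\Pi(u,u')|^2$. By (3.6), these quadruples contribute $\lesssim K^{-1}$ for each $v$.

For every other quadruple, sum over $v\in\mathcal S$ first. The set $\mathcal S\cap\bigcap_i(\mathcal C-u_i)$ is convex, and the congruence conditions define at most one class modulo $N$. Theorem 4 bounds the sum of the product of the four $W$'s by $O(Q^{2-c})$. There are at most $K^8$ quadruples, each with weight $\lesssim K^{-4}$.

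Adding over the squares, we obtain
$$\sum_v\|A_v\|^4\lesssim Q^2K^{-1}+K^6Q^{2-c}\ll Q^2K^{-1}.\tag{3.7}$$
Apply Hölder's inequality to (3.4), using (3.5) and (3.7). This gives
$$\Sigma\lesssim Q^4K^{-1/4}+Q^{7/2}K^2.$$
The proposition follows with $c_1=c/28$. ∎

## 4. Shifted convolution sums in short intervals

Call a sequence $\lambda(n)$ *admissible* if it is one of the following.

1. The divisor function.
2. The sequence $\lambda_f(n)$ of Theorem 1.
3. The number of representations of $n$ by a positive definite rational binary quadratic form, on a coset of a lattice in $\mathbb Q^2$ on which the form takes integer values.

These sequences are real and $O(n^\varepsilon)$, by Deligne's theorem in case 2.

**Theorem 5.** *There is an absolute $\vartheta>0$ with the following property. Fix admissible $\lambda_1,\lambda_2$ and $h\ge1$. For each $X$ there is a number $\mathfrak m(X)$ such that, uniformly for $0\le y\le X^{3/4}$,*
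$$\sum_{X<n\le X+y}\lambda_1(n)\lambda_2(n+h)=\mathfrak m(X)\,y+O\big(yX^{-\vartheta}+X^{2/3-\vartheta}\big).$$

### 4.1. Voronoi summation

For each admissible $\lambda$ there is an integer $N\ge1$ such that, for coprime $d$ and $q\ge1$ and for $g\in C_c^\infty(0,\infty)$,
$$\begin{aligned}\sum_n\lambda(n)e\Big(\frac{n\bar d}q\Big)g(n)={}&\frac1q\int g(t)\Big(a_0+a_1\log\frac t{q^2}\Big)dt\\&+\frac1q\sum_\pm\sum_{m\ge1}\lambda^\pm(m)\,e\Big(\mp\frac{md}{Nq}\Big)\int g(t)\,\mathcal J^\pm\Big(\frac{4\pi\sqrt{mt/N}}q\Big)dt.\end{aligned}\tag{4.1}$$
Here $\mathcal J^+$ is the Bessel function $Y_0$ or a fixed $J_\nu$, and $\mathcal J^-=K_0$. The numbers $a_0$, $a_1$ and $\lambda^\pm(m)\ll m^\varepsilon$ depend on $(d,q)$ only through its class modulo $N$. We may replace $N$ by any multiple.

In cases 1 and 2 this is the classical formula, with $N=1$ [Ju1, Chapter 1].

In case 3, the theta series $\Theta(z)=\sum_{n\ge0}\lambda(n)e(nz)$ has period $1$ and is modular of weight one for some $\Gamma(N)$. Its transforms under $\mathrm{SL}_2(\mathbb Z)$ are linear combinations of binary theta series [Iw2, Chapter 10]. Thus, if $\gamma$ has bottom row $(q,d)$, the expansion $\Theta|\gamma=\sum_{m\ge0}b(m)e(mz/N)$ depends only on $(d,q)$ modulo $N$, and $b(m)\ll(1+m)^\varepsilon$. For $\zeta\in\mathbb H$,
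$$\Theta\Big(\frac{\bar d}q+\zeta\Big)=-\frac1{q\zeta}\sum_{m\ge0}b(m)\,e\Big(-\frac{md}{Nq}-\frac m{Nq^2\zeta}\Big).$$
We also have $\int_0^\infty J_0(4\pi\sqrt{at})\,e(t\zeta)\,dt=-e(-a/\zeta)/(2\pi i\zeta)$. By Fourier inversion, $g$ is a superposition of the functions $e(t\zeta)$ with $\operatorname{Im}\zeta=1$, with a rapidly decreasing weight. This gives (4.1) with $a_0=2\pi ib(0)$, $\lambda^+=2\pi ib$ and $a_1=\lambda^-=0$.

### 4.2. Proof of Theorem 5

Take $N$ valid for both sequences. Put $Q=X^{1/3}$ and $H=Q^2/Z$. For $X\le x\le X+X^{3/4}$ let
$$\mathcal A(x)=\sum_n\lambda_1(n)\lambda_2(n+h)V\Big(\frac{n-x}H\Big)V\Big(\frac{n+h-x}H\Big).$$
We shall prove that, with $\mathfrak m$ independent of $x$,
$$\mathcal A(x)=\mathfrak mH+O(H/Z).\tag{4.2}$$

This suffices. In $H^{-1}\int_X^{X+y}\mathcal A(x)\,dx$, the weight of $\lambda_1(n)\lambda_2(n+h)$ is bounded. It equals $1+O(1/H)$ for $X+H\le n\le X+y$, and it vanishes unless $X\le n\le X+y+H$. So the sum in Theorem 5 is $\mathfrak my+O(y/Z+HX^\varepsilon)$, and we may take $\vartheta=\eta/4$.

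**The Farey dissection.** Put $S_i(\alpha)=\sum_n\lambda_i(n)V((n-x)/H)e(n\alpha)$. Then
$$\mathcal A(x)=\int_0^1S_1(\alpha)\overline{S_2(\alpha)}e(h\alpha)\,d\alpha.$$
Use the Farey dissection of order $Q$. If the left neighbour of $a/q$ has denominator $d$, then $a\equiv\bar d\pmod q$, and their mediant is $a/q-1/(q(q+d))$. The pairs $(d,q)$ that occur are exactly the coprime pairs in the triangle $\mathcal T=\{d,q\le Q<d+q\}$.

The map $\alpha\mapsto-\alpha$ conjugates the integrand and exchanges left and right half-arcs. Therefore
$$\mathcal A(x)=2\operatorname{Re}\sum_{(d,q)\in\mathcal T}\kappa_h(d,q)\int_{-1/(q(q+d))}^0(S_1\overline{S_2})\Big(\frac{\bar d}q+\beta\Big)e(h\beta)\,d\beta.\tag{4.3}$$
Throughout, $|\beta|\le1/(qQ)$.

**Transforming the sums.** Drop the index $i$, and apply (4.1) with $g(t)=V((t-x)/H)e(\beta t)$. The Bessel arguments are $\gg(mQ)^{1/2}$, so the $K_0$ terms are negligible. For $y\ge1$ we have
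$$\mathcal J^+(4\pi y)=\sum_\pm U_\pm(y)e(\pm2y),\qquad U_\pm^{(j)}(y)\ll_jy^{-1/2-j}.$$
Up to a negligible error, it follows that
$$S\Big(\frac{\bar d}q+\beta\Big)=S^0+S^1,\qquad S^0=c_0(q),\qquad S^1=\sum_{s\neq0}c_s(q)e(\phi_s(d,q)).$$
Here $c_0(q)$ is the first term on the right of (4.1). For $s=\pm\sqrt{m/N}\ne0$,
$$c_s(q)=\frac{\lambda^+(m)}q\int V\Big(\frac{t-x}H\Big)U_\pm\Big(\frac{|s|\sqrt t}q\Big)e\Big(\beta t+\frac{2s(\sqrt t-\sqrt x)}q\Big)dt.\tag{4.4}$$

Substitute $t=x+Hu$. If $|s|>Z^2Q^{1/2}$, the term involving $s$ dominates the derivative of the phase. That derivative has size
$$\asymp\frac{H|s|}{q\sqrt x}\gg\frac{|s|}{ZQ^{1/2}}>Z,$$
and the higher derivatives are smaller. Repeated integration by parts shows that these terms are negligible in total. We omit them from now on.

If $|s|\le Z^2Q^{1/2}$, the phase differs from its linearisation at $u=0$ by a function all of whose derivatives are $O(|s|H^2q^{-1}x^{-3/2})=O(1)$. Hence, for every $A$,
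$$c_s(q)\ll_A\frac{Q^\varepsilon H}{(q|s|)^{1/2}Q^{3/4}}\Big(1+H\Big|\beta+\frac s{q\sqrt x}\Big|\Big)^{-A}.\tag{4.5}$$

**The moduli $q\le Q_0$.** Fix $q$ and $\beta$. By (4.5), only those $s$ with $|\beta+s/(q\sqrt x)|\le Z/H$ matter. They lie in an interval of length $O(Z^2qQ^{-1/2})$. So the numbers $m=Ns^2$ lie in an interval of length $O(Z^4q)$.

Split the values of $d$ into classes modulo $N$, which fixes the coefficients. Then extend each sum to all $d$ modulo $Nq$. Each class modulo $Nq$ contains $O(Z^4)$ relevant values of $m$. Orthogonality gives, up to a negligible error,
$$\sum_d|S^1|^2\ll Z^4q\sum_{s\ne0}|c_s(q)|^2.$$
Integrate over $\beta$ using (4.5). With the ranges of $d$ and $\beta$ as in (4.3),
$$\sum_{q\le Q_0}\sum_d\int|S^1|^2d\beta\ll Q^\varepsilon Z^4\,\frac{Q_0H}{Q^{3/2}}\sum_{m\le NZ^4Q}m^{-1/2}\ll Q^\varepsilon HZ^{-4}.$$
By Plancherel's theorem,
$$\sum_{q\le Q_0}\sum_d\int_{\mathbb R}|S^0|^2d\beta\ll H\log^3Q.$$
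By Cauchy–Schwarz, we may replace $S_1\overline{S_2}$ by $S_1^0\overline{S_2^0}$ in this part of (4.3), with error $O(H/Z)$.

On the support of $g$ we have $\log t=\log X+O(X^{-1/4})$. By Plancherel again, replacing $\log t$ by $\log X$ in $S_i^0$ costs $O(HX^{-1/4+\varepsilon})$. After this, $S_i^0$ is $e(\beta x)$ times a function independent of $x$. The moduli $q\le Q_0$ therefore contribute $\mathfrak mH+O(H/Z)$, with $\mathfrak m$ independent of $x$.

**The moduli $q>Q_0$.** Now $|\beta|\le Z^{10}Q^{-2}$. Fix $\beta$ and the class of $(d,q)$ modulo $N$. This fixes $a_0,a_1$ and $\lambda^+$, and the formulas for $c_s(q)$ then make sense for all real $q\in[Q_0/2,2Q]$.

These coefficients satisfy (3.1). For $c_0$ this is immediate. For $s\neq0$, estimate (4.4) and its $q$-derivative trivially, using $s(\sqrt t-\sqrt x)/q\lesssim1$. Thus each $S_i^0+S_i^1$ agrees on the given class with a wave sum.

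The region of summation is the convex set $\mathcal T\cap\{q>Q_0\}$, with its convex subset $\{q(q+d)>1/|\beta|\}$ removed. Apply Proposition 3.1 to both sets and integrate over $\beta$. The contribution is
$$\lesssim Q^{-2}Q^{4-c_1}=HZQ^{-c_1}.$$
The constant $c_1$ and the exponent of $Z$ implicit here do not depend on $\eta$. We fix $\eta$ so small that this contribution is $O(H/Z)$. This proves (4.2), and with it Theorem 5. ∎

## 5. Proofs of Theorems 1 and 2

**Lemma 5.1.** *Let $C(X)$ be a fixed finite sum of sums $\sum_{n\le X}\lambda_1(n)\lambda_2(n+h)$ as in Theorem 5. Suppose that $C=M+E$, where $M''(X)\ll X^{-1+\varepsilon}$ and*
$$\int_X^{2X}|E(t)|^2dt\ll X^{2+\varepsilon}.\tag{5.1}$$
*Then $E(X)\ll X^{2/3-\vartheta/3+\varepsilon}$.*

*Proof.* We may assume $\vartheta<1/10$. Put $Y=X^{2/3+2\vartheta/3}$. The main term of Theorem 5 vanishes on taking a second difference, and the second difference of $M$ is $O(Y^2X^{-1+\varepsilon})$. Hence
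$$E(X)=2E(X+y)-E(X+2y)+O(YX^{-\vartheta})\qquad(0\le y\le Y).$$
Average over $y$ and use Cauchy–Schwarz. This gives $E(X)\ll X^{1+\varepsilon}Y^{-1/2}+YX^{-\vartheta}$, as required. ∎

The mean square bound (5.1) is known for each of the error terms in Theorems 1 and 2:

- for $\tau(n)\tau(n+h)$ with fixed $h$, by Ivić and Motohashi [IvM];
- for $\lambda_f(n)\lambda_f(n+h)$ with fixed $f$ and $h$, see Nordentoft, Petridis and Risager [NPR];
- for $\mathcal N-\mathcal M$ with any fixed $\Gamma,z,w$, by Chamizo [Ch].

Theorem 1 follows with $\delta=\vartheta/4$. For Theorem 2, it remains to write $\mathcal N$ as a sum of shifted convolutions.

Choose $g_z,g_w\in\mathrm{SL}_2(\mathbb R)$ taking $i$ to $z$ and $w$. Let $\iota_z,\iota_w\in\mathcal B$ fix $z,w$ and have square $-\Delta$. After changing their signs if necessary,
$$g_z^{-1}\iota_zg_z=g_w^{-1}\iota_wg_w=\sqrt\Delta\begin{pmatrix}0&1\\-1&0\end{pmatrix}.$$
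The map $\gamma\mapsto\iota_z\gamma\iota_w^{-1}$ is a $\mathbb Q$-linear involution of $\mathcal B$. Let $\mathcal B_\pm$ be its eigenspaces, and write $\gamma=\gamma_++\gamma_-$ accordingly.

If $g_z^{-1}\gamma g_w=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$, the involution replaces this matrix by $\left(\begin{smallmatrix}d&-c\\-b&a\end{smallmatrix}\right)$. So $\mathcal B_\pm$ are planes, and the rational quadratic forms $P_\pm=\pm\det\gamma_\pm$ are
$$P_+=\frac{(a+d)^2+(b-c)^2}4,\qquad P_-=\frac{(a-d)^2+(b+c)^2}4.$$
They are positive definite on $\mathcal B_\pm$, and $\det\gamma=P_+-P_-$. If $\det\gamma=1$, then
$$2\cosh\operatorname{dist}(z,\gamma w)=a^2+b^2+c^2+d^2=2+4P_-.$$

The given order $\mathcal O$ is a finite disjoint union of cosets $\mathcal L_+\times\mathcal L_-$ of the lattice $(\mathcal O\cap\mathcal B_+)\oplus(\mathcal O\cap\mathcal B_-)$. Choose $h\ge1$ such that $hP_\pm$ is integer-valued on every $\mathcal L_\pm$. Let $r_{\mathcal L_\pm}(n)$ count the solutions of $hP_\pm=n$ in $\mathcal L_\pm$. These sequences are admissible, and
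$$\mathcal N(X;z,w)=\sum_{\mathcal L_+\times\mathcal L_-}\ \sum_{0\le n\le h(X-2)/4}r_{\mathcal L_-}(n)\,r_{\mathcal L_+}(n+h).$$
After a linear change of variable, Lemma 5.1 gives Theorem 2. The stated special case is $\Gamma=\mathrm{SL}_2(\mathbb Z)$ and $z=w=i$, where $\mathcal M=6X$. ∎

## 6. Proof of Theorem 3

Fix $z\in\mathbb H$ and $h\ne0$. Let $\Lambda=\mathbb Zz+\mathbb Z$, with the integral determinant pairing $[v,y]=\operatorname{Im}(\bar vy)/\operatorname{Im}z$. For primitive $v\in\Lambda$, choose $v'\in\Lambda$ with $[v,v']=1$ and put
$$\Psi(v)=e\big(h\operatorname{Re}(v'/v)\big).$$
Put $\Psi(v)=0$ for other $v$. Thus $\Psi(cz+d)=e(h\operatorname{Re}\gamma z)$ when $\gamma\in\mathrm{SL}_2(\mathbb Z)$ has bottom row $(c,d)$.

**Proposition 6.1.** *For $0\le H\le x^{7/10}$,*
$$\sum_{x<|v|^2\le x+H}\Psi(v)\ll x^\varepsilon\big(H^{3/4}x^{3/20}+x^{3/5}\big).$$

*Proof.* Put
$$T=x/H,\qquad P=x^{1/5},\qquad\sigma=H^{1/4}x^{-3/20},\qquad L=x^{1/2}T^{-3/4}.$$
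These satisfy
$$L=P\sigma^3,\qquad T^{1/2}L^2=H,\qquad x^{1/2}T^{1/4}\sigma=P^3,\qquad\sigma\le P^{1/8}.$$
If $\sigma$ is bounded, the trivial estimate $O(H+x^{1/2})$ suffices. So assume that $\sigma$ is large. We must prove the bound $x^\varepsilon H/\sigma$.

We use a standard fact. For a planar lattice with covolume $a$ and shortest nonzero vector of length $\lambda$, the number of points in any square of side $\ell$ is
$$\ell^2/a+O(1+\ell/\lambda).\tag{6.1}$$

*Step 1: sectors.* Cut the annulus into $\asymp T^{1/2}$ equal sectors. For the sector with central argument $\theta$, use the area-preserving coordinates
$$v=e^{i\theta}\big(T^{-1/4}v_1+iT^{1/4}v_2\big),\qquad\|v\|=\max(|v_1|,|v_2|).$$
In these coordinates the sector lies in a square $\mathcal S$ of side $\asymp L$, on which $v_1\asymp x^{1/2}T^{1/4}$ and $v_2\ll L$. In the original coordinates both sides of $\mathcal S$ exceed $1$, so it contains $O(L^2)$ points of $\Lambda$.

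Call the sector *bad* if some nonzero $y\in\Lambda$ has $\|y\|\le\sigma^{-1/2}$. Such a vector satisfies
$$|y|\le2\sigma^{-1/2}T^{1/4},\qquad|\cos(\arg y-\theta)|\le\sigma^{-1/2}T^{-1/4}/|y|.$$
It therefore accounts for $O(\sigma^{-1/2}T^{1/4}/|y|)$ sectors. Summing over $y$ gives $O(T^{1/2}/\sigma)$ bad sectors, which contribute $O(H/\sigma)$.

It remains to bound the sum over each other sector by $x^\varepsilon L^2/\sigma$.

*Step 2: inserting the weights.* Let $\mathcal Y$ be the set of primitive $y\in\Lambda$ with $(y_1,y_2)\in[\sigma,2\sigma]^2$. Möbius inversion and (6.1) give
$$|\mathcal Y|=\frac{\sigma^2}{\zeta(2)\operatorname{Im}z}+O(\sigma^{3/2}\log\sigma)\asymp\sigma^2.$$
For $v\in\mathcal S$ and $y\in\mathcal Y$ we have $[v,y]\asymp P^3$. With $p$ running over the primes in $(P,2P]$, put
$$\omega_y(v)=\#\{p:p\mid[v,y]\}\ll1,\qquad\mu=\sum_p\frac1p\asymp\frac1{\log x}.$$

For distinct $y,y'\in\mathcal Y$ we have $0<|[y,y']|\ll\sigma^2$, which is less than $P$. So the conditions $p\mid[v,y]$ and $p'\mid[v,y']$ define a sublattice of index $pp'$, even if $p=p'$. It contains the independent vectors $p'y$ and $py'$, of norm $O(P\sigma)$. By Minkowski's second theorem, its shortest vector has norm $\gg P/\sigma$. Thus (6.1) counts its points in $\mathcal S$ with error $O(L\sigma/P)$.

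For $\Lambda$ itself, and for the sublattice defined by one of the two conditions, the error is $O(L\sigma^{1/2})$. On expanding the following product, the main terms cancel, and we get
$$\sum_{v\in\mathcal S}(\omega_y(v)-\mu)(\omega_{y'}(v)-\mu)\ll PL\sigma=L^2/\sigma^2.$$
Including the terms $y=y'$ gives
$$\sum_{v\in\mathcal S}\Big|\frac1{|\mathcal Y|}\sum_{y\in\mathcal Y}\omega_y(v)-\mu\Big|^2\ll L^2/\sigma^2.$$
By Cauchy–Schwarz, as in (2.2), it suffices to prove for each $y\in\mathcal Y$ that
$$\sum_{v\text{ in the sector}}\Psi(v)\omega_y(v)\ll x^\varepsilon L^2/\sigma.\tag{6.2}$$

*Step 3: summing along lines.* Choose $y^*\in\Lambda$ with $[y^*,y]=1$, and write $v=qy^*+ny$. Then $q=[v,y]\asymp P^3$ runs over an interval $I$ of length $O(L\sigma)$. For each $q$, the variable $n$ runs over $O(1)$ intervals of length at most $L_1$, where $2P\sigma^2\le L_1\ll P\sigma^2$. The weight $\omega_y$ depends only on $q$.

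If $v'=ay^*+by$ and $[v,v']=qb-na=1$, then $v'/v=a/q+y/(qv)$. Hence
$$\Psi(v)=\kappa_{-h}(n,q)+O(1/q).$$
Let $q^\sharp$ be the squarefull part of $q$. We claim that, if $\omega_y\neq0$, the sum over each of the intervals satisfies
$$\sum_n\kappa_{-h}(n,q)\ll x^\varepsilon P\sigma\min(q^\sharp,\sigma^2)^{1/2}.\tag{6.3}$$

This is trivial if $q^\sharp>\sigma^2$. Otherwise, choose a prime $p\mid q$ in $(P,2P]$, and write $q=mr$ with $m=pq^\sharp$. Then $r$ is squarefree and coprime to $m$, and $m\le L_1\le r\ll P^2$.

Factor $\kappa_{-h}(n,q)$ by the Chinese remainder theorem. Remove the factor of period $m$ by (2.1), with $B=\lfloor L_1/m\rfloor$. The term $t=0$ contributes $O(L_1m)$. For $t\ne0$, the phase is $b(\overline{n+tm}-\bar n)/r$, where $\gcd(b,r)=\gcd(h,r)$. Complete the sum, and use Weil's bound at the primes not dividing $ht$. This bounds the inner sum in (2.1) by $O(x^\varepsilon r^{1/2}\gcd(t,r)^{1/2})$.

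The square of the sum in (6.3) is therefore
$$\ll x^\varepsilon L_1(m+r^{1/2})\ll x^\varepsilon P^2\sigma^2q^\sharp.$$
This proves the claim.

*Step 4: summing over $q$.* The values with $q^\sharp\le L\sigma$ contribute to $\sum_{q\in I}\min(q^\sharp,\sigma^2)^{1/2}$ an amount
$$\ll L\sigma\sum_{\substack{a\le L\sigma\\ a\text{ squarefull}}}a^{-1/2}\ll L\sigma\log x.$$
If $q^\sharp>L\sigma$, then $q=g^2k$ with $g\ge(q^\sharp)^{1/3}>\sigma$. There are $O(L+P)$ such $q\in I$ with $g\le P$. If $g>P$, then $k\ll P$, and each $k$ admits $O(1+L\sigma P^{-3/2})=O(1)$ values of $g$. So there are $O(L)$ of these $q$ in all, and they contribute $O(L\sigma)$.

By (6.3), the left side of (6.2) is $\ll x^\varepsilon P\sigma\cdot L\sigma=x^\varepsilon L^2/\sigma$. ∎

*Proof of Theorem 3.* By definition,
$$T_m(4a)=2\sum_{\mathfrak q}\chi_{D_1}(\mathfrak q)\,e(-m\operatorname{Re}z_{\mathfrak q}),$$
where $\mathfrak q$ runs over the forms $[a,b,*]$ of discriminant $D$, modulo translation. There are finitely many classes of forms, and $\chi_{D_1}$ is constant on each. If a representative has root $z$ and first coefficient $a_0$, then the form with root $\gamma z$ has first coefficient $a_0|cz+d|^2$.

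So $\sum_{x<c\le x+H}T_m(c)$ is a fixed finite linear combination of sums as in Proposition 6.1, and it satisfies the same bound.

Kohnen's identity ([Ko, Proposition 5]; see [GS, §2]) states that
$$T_f(c)=\sum_{k\mid(f,c/4)}\Big(\frac{D_1}k\Big)\sqrt{\frac{2k}c}\;S^+\Big(D_2,\frac{f^2}{k^2}D_1,\frac ck\Big).\tag{6.4}$$
Möbius inversion gives
$$\sqrt{2/c}\;S^+(D_2,f^2D_1,c)=\sum_{k\mid(f,c/4)}\mu(k)\Big(\frac{D_1}k\Big)T_{f/k}(c/k).$$
Every pair $(m,n)$ in (1.1) has the form $(D_2,f^2D_1)$. Put $U=x^{8/25}$. By partial summation, uniformly for $0\le H\le x/U$,
$$\sum_{\substack{x<c\le x+H\\4\mid c}}\frac{S^+(m,n,c)}c\ll x^{-1/2}(x/U)^{3/4}x^{3/20+\varepsilon}=x^{4/25+\varepsilon}.\tag{6.5}$$

We now use the spectral input from [GS, §§4–5], which follows the method of Goldfeld and Sarnak [GoS]. For $mn<0$, the series
$$\mathcal Z(s)=\sum_{4\mid c}S^+(m,n,c)\,c^{-1-s}$$
continues holomorphically to $\operatorname{Re}s>0$, and is $O((1+|s|)^{1/2})$ on $\operatorname{Re}s\ge\varepsilon$.

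Let $\varphi$ be smooth and nonincreasing, equal to $1$ on $[0,1]$ and to $0$ on $[1+1/U,\infty)$, with $\varphi^{(j)}\ll U^j$. For $\varepsilon\le\operatorname{Re}s\le1$, its Mellin transform satisfies $\tilde\varphi(s)\ll|s|^{-1}(1+|s|/U)^{-2}$. Hence
$$\sum_{4\mid c}\frac{S^+(m,n,c)}c\,\varphi\Big(\frac cx\Big)=\frac1{2\pi i}\int_{(\varepsilon)}\mathcal Z(s)\tilde\varphi(s)x^s\,ds\ll x^\varepsilon U^{1/2}=x^{4/25+\varepsilon}.$$
The terms with $c>x$ are removed by (6.5) and partial summation. This proves (1.1).

Estimate (1.2) follows from (1.1), (6.4) and partial summation. Finally, by [AD, (3.3) and Lemma 3.2], the error term in (1.3) is exactly
$$\sum_{4\mid c\ge2\sqrt{|D|}/Y}T_m(c)\sinh\Big(\frac{4\pi m\sqrt{|D|}}c\Big).$$
By (1.2) and partial summation, this is $O(Y^{17/50-\varepsilon})$. ∎
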